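\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\defn}[1]{\textbf{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title[Self-repelling walks with directed edges]{Strongly self-repelling walks with directed edges on the honeycomb lattice have range exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The self-repelling walk with directed edges leaves its current site along an edge with probability proportional to $e^{-\beta k}$, where $k$ counts its earlier crossings of that edge in the same direction. T\'oth and Vet\H{o} (2008) found its asymptotic behavior on $\Z$. On the honeycomb lattice with $\beta\geq6.4$, we prove that the walk is recurrent, that its range at time $t$ divided by $t^{1/3}$ converges to a convex body, and that its local times converge to a cone. The same holds, with exponent $1/(d+1)$, on periodic graphs in $\R^d$ whose connective constant is below an explicit function of $\beta$, and on anisotropic $\Z^d$ for large $\beta$. Thus self-repulsion can make a walk recurrent in any dimension.
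\end{abstract}

\maketitle

\section{Introduction}

A \defn{self-repelling walk} favors the moves that it has made least often. In the version with \defn{directed edges}, each edge has one counter for each direction, and the walker consults only the counters that point away from its position.

\citet{TV} introduced this walk on $\Z$. They showed that its local times after $t$ steps form a deterministic triangle whose height and width have order $t^{1/2}$. Their Ray--Knight argument needs a graph without cycles. \citet[Section~1.2]{CGLL} point to walks of this kind in higher dimensions as untreated, and to our knowledge neither recurrence nor the growth of the range was known on any lattice of dimension at least two. We determine both on the honeycomb lattice at strong repulsion, and on a family of lattices in every dimension. The method extends the one that \citet{BP} devised for the Eulerian walker.

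\subsection{Main results}

A \defn{periodic graph} in $\R^d$ is a connected, locally finite simple graph $G=(V,E)$ with $V\subset\R^d$ that is invariant under translation by a lattice $\Lambda$ of rank $d$ and has finitely many vertex orbits. We assume that the origin $o$ is a vertex. Give the undirected edges positive $\Lambda$-invariant weights $w_{xy}$, and fix $\beta>0$. The walk starts at $X_0=o$. Let $\ell_t(x\to y)$ be the number of its first $t$ steps that go from $x$ to $y$. When $X_t=x$,
\begin{equation}\label{eq:rule}
\P\{X_{t+1}=y\mid X_0,\ldots,X_t\}
=\frac{w_{xy}\,e^{-\beta\ell_t(x\to y)}}{\sum_{z\sim x}w_{xz}\,e^{-\beta\ell_t(x\to z)}}
\qquad(y\sim x).
\end{equation}
The \defn{range} is $R_t\coloneqq\{X_0,\ldots,X_t\}$, and the \defn{local time} is $L_t(x)\coloneqq\sum_{y\sim x}\ell_t(x\to y)$. The \defn{connective constant} $\lambda(G)$ is the exponential growth rate of the number of self-avoiding paths from a vertex.

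\begin{theorem}\label{thm:main}
Assume one of the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ is a periodic graph in $\R^d$, all weights equal one, and
\begin{equation}\label{eq:criterion}
\lambda(G)\Bigl(1-\tfrac12\bigl(1-e^{-\beta/2}\bigr)^2\Bigr)<1.
\end{equation}
\item $G=\Z^d$, the edges parallel to the $i$th axis have weight $w_i$,
\begin{equation}\label{eq:anisotropy}
\sum_{j\ne i}\frac{\sqrt{w_iw_j}}{w_i+w_j}<\frac14\qquad\text{for every }i,
\end{equation}
and $\beta$ exceeds a constant that depends on the weights.
\end{enumerate}
Then there are a deterministic constant $\kappa>0$ and a deterministic convex function $\mu:\R^d\to[0,\infty)$, positively homogeneous and positive away from the origin, such that the following hold almost surely.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The walk visits every vertex infinitely often.
\item The local times form a cone:
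\[
\sup_{x\in V}\left|\frac{L_t(x)}{\deg(x)}-\bigl(\kappa t^{1/(d+1)}-\mu(x)\bigr)^+\right|=o\bigl(t^{1/(d+1)}\bigr).
\]
\item With $B\coloneqq\{\mu\leq1\}$, we have $t^{-1/(d+1)}R_t\to\kappa B$ in Hausdorff distance, and $|R_t|\,t^{-d/(d+1)}$ converges to a deterministic limit in $(0,\infty)$.
\end{enumerate}
\end{theorem}

On $\Z$, condition \eqref{eq:criterion} holds for every $\beta>0$. Here are examples in higher dimensions.

\begin{proposition}\label{prop:examples}
Condition \eqref{eq:criterion} holds
\begin{enumerate}[label=\textup{(\roman*)}]
\item on the honeycomb lattice, for $\beta\geq6.4$;
\item on every periodic graph of maximum degree three, for all large $\beta$;
\item for every $\beta>0$, on any periodic graph whose edges have been subdivided sufficiently many times.
\end{enumerate}
\end{proposition}

Condition \eqref{eq:anisotropy} holds on $\Z^2$ when $w_1\geq14w_2$, and on $\Z^d$ when $w_i\geq100w_{i+1}$ for every $i<d$. For $d\geq3$, the walk with $\beta=0$ is transient on every periodic graph. In these dimensions the recurrence in Theorem~\ref{thm:main} is therefore caused by the repulsion.

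The theorem does not cover the square lattice with equal weights, nor weak repulsion on the honeycomb lattice. We discuss these cases in Section~\ref{sec:open}.

\subsection{Proof overview}

A \defn{circuit} from $x$ consists of $\deg(x)$ successive returns to $x$. We show that $n$ circuits carry the walk a distance of order $n$. The next circuit then takes order $n^d$ steps, which explains the exponent $1/(d+1)$.

For the Eulerian walker, \citet{BP} obtain such linear growth from two ideas. The abelian property makes the number of circuits a subadditive passage time. Cancelling opposite traversals shows that fast growth requires a path with an unlikely local property. Their argument uses the periodicity of a rotor: a circuit restores the interior of the range exactly. Nothing is restored in our model, and we adapt the argument in three steps.

\medskip
\noindent\textbf{Step 1.} The successive exits from a vertex can be sampled in advance, so walks from all starting points live on one probability space. Let $\tau_n(x,y)$ measure how far the normalized local time at $y$ lags behind $n$ after $n$ circuits from $x$. These passage times obey a triangle inequality, but its second term is evaluated at a random value of $n$. The subadditive ergodic theorem does not apply. Instead we prove that well separated values of $n$ use almost independent randomness, and obtain the limit $\mu$ from subadditivity in distribution.

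\medskip
\noindent\textbf{Step 2.} When the walk is at $y$, some self-avoiding path from $o$ to $y$ has been crossed more often forward than backward along every edge. The forward crossing numbers on this path are dominated by the Ray--Knight chain of the \emph{one-dimensional} walk on the path. This replaces the live paths of \citet{BP}.

\medskip
\noindent\textbf{Step 3.} With equal weights, the Ray--Knight chain has an exact exponential martingale and a negative drift. The chance that it keeps its height for $k$ steps decays exponentially in $k$. Under \eqref{eq:criterion} this decay beats the number of paths.

\subsection{Related work}

The ``true'' self-avoiding walk of \citet{APP} is repelled by its local time at sites. It is predicted to be diffusive for $d\geq3$ and logarithmically superdiffusive for $d=2$. For rigorous results on versions of that model, see \citet{HTV} in $d\geq3$ and \citet{TVa} in $d=2$. \citet{Toth} analyzed repulsion by undirected edges on $\Z$. Theorem~\ref{thm:main} shows that directing the edges can change the behavior in every dimension. For directed edges on $\Z$, \citet{MPV} proved the conjecture of \citet{TV} that $X_t/\sqrt t$ has a uniform limit law.

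The closest work is \citet{BP}, who prove recurrence and a shape theorem for Eulerian walkers with independent uniform rotors on $\Z^2$ and on doubly periodic graphs of maximum degree three. The model is due to \citet{PDDK}. That proof builds on the circuits of \citet{FLP} and the live paths of \citet{AH}. Lemma~\ref{lem:carry} below extends Lemma~2.7 of \citet{BP}. Summing a one-dimensional estimate over paths is also the strategy of \citet{ACK} for linear reinforcement. The second-moment argument in Proposition~\ref{prop:limit} is that of \citet{Kesten} and \citet{Hammersley}.

The radius $t^{1/(d+1)}$ also occurs for centrally excited walks \citep{BNPS}, whose rule contains a drift toward the origin. It is conjectured for strongly once-reinforced walk, where \citet{BPonce} prove the corresponding lower bound on the range. Other planar walks with memory that are known to be recurrent include those of \citet{Chan} and \citet{Qin}.

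\subsection{Notation and conventions}

\begin{itemize}
\item A \defn{path} $\gamma=(x_0,\ldots,x_k)$ has distinct vertices, and $|\gamma|=k\geq1$ is its length.
\item $d_G$ is the graph distance. It is comparable to the Euclidean distance.
\item Constants $c,C>0$ may depend on $G$, the weights, and $\beta$, unless we say otherwise.
\item A quantity is \defn{negligible} if it is $O(N^{-p})$ for every $p$, uniformly in the other parameters. An event is \defn{overwhelming} if its complement has negligible probability.
\end{itemize}

\section{Basic facts}

We first sample all exits in advance. The rest of this section is deterministic.

\subsection{Clocks and circuits}

We use Rubin's construction \citep{Davis}. Let $\omega=(\omega_{e,j})$ be independent exponential variables of mean one, indexed by directed edges $e$ and integers $j\geq0$. The $k$th \defn{ring} of $e$ occurs at time
\[
\zeta_e(k)\coloneqq w_e^{-1}\sum_{j=0}^{k-1}e^{\beta j}\omega_{e,j}.
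\]
Listing the rings of the edges leaving $y$ in increasing order gives a sequence of edges, the \defn{stack} at $y$. On its $i$th departure from $y$, a walk takes the $i$th edge of this stack. By the memoryless property, it follows the rule \eqref{eq:rule}. For $e$ leaving $y$, let $K_e(i)$ count the occurrences of $e$ among the first $i$ entries.

An \defn{odometer} is a finitely supported function $u:V\to\Z_{\geq0}$. For $e$ leaving $y$, write $u(e)\coloneqq K_e(u(y))$, and set
\[
Iu(y)\coloneqq\sum_{z\sim y}u(z\to y).
\]
The operator $I$ is monotone, and $\sum_y Iu(y)=\sum_y u(y)$. Call $u$ \defn{balanced} if $Iu=u$. The odometer of a finite walk counts its departures from each vertex, and it is balanced when the walk is closed.

Part (b) of the next lemma is a form of the least action principle; see \citet{DF} and \citet{BL}.

\begin{lemma}\label{lem:action}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
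\item If $Iu\geq u$ everywhere, then $u$ is balanced. The maximum of finitely many balanced odometers is balanced.
\item If $v$ is balanced and $v(x)\geq n\deg(x)$, then the walk from $x$ completes $n$ circuits, and its odometer at that time is at most $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (a) holds because $Iu$ and $u$ have the same sum. A maximum of balanced odometers satisfies $Iu\geq u$ by monotonicity.

For (b), suppose that before completing $n$ circuits the walk is about to exceed $v$ for the first time, at a vertex $y$. Its odometer $u$ satisfies $u\leq v$ and $u(y)=v(y)$. If $y\neq x$, then $v(y)+1=Iu(y)\leq Iv(y)=v(y)$. If $y=x$, then the walk has already returned $v(x)\geq n\deg(x)$ times. Both are impossible. Since $v$ has finite sum, the circuits are completed.
\end{proof}

\subsection{The passage time}

When the walk from $x$ completes $n$ circuits, let $u^{x,n}$ be its odometer at that time, with $u^{x,0}=0$. Define
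\[
U^{x,n}(y)\coloneqq\frac{u^{x,n}(y)}{\deg(y)},
\qquad
\tau_n(x,y)\coloneqq n-\lfloor U^{x,n}(y)\rfloor.
\]
Then $U^{x,n}$ increases with $n$, $\tau_n(x,x)=0$, and $\tau_n(x,y)\leq n$. Lemma~\ref{lem:action}(b) gives the triangle inequality: for every integer $m$ with $0\leq m\leq n-\tau_n(x,y)$,
\begin{equation}\label{eq:triangle}
u^{y,m}\leq u^{x,n},
\qquad\text{and hence}\qquad
\tau_n(x,z)\leq n-m+\tau_m(y,z)\quad(z\in V).
\end{equation}

\subsection{Carrying paths}

For distinct neighbors $x,z$ of $y$ and an integer $a\geq1$, let
\[
F_{xyz}(a)\coloneqq\#\{k\geq1:\zeta_{y\to z}(k)<\zeta_{y\to x}(a)\},
\qquad F_{xyz}(0)\coloneqq0.
\]
This nondecreasing map depends only on the stack at $y$. Every odometer satisfies
\begin{equation}\label{eq:transfer}
u(y\to x)<a\quad\Longrightarrow\quad u(y\to z)\leq F_{xyz}(a),
\end{equation}
because all the rings used at $y$ then precede the $a$th ring of $y\to x$. For a path $\gamma=(x_0,\ldots,x_k)$, let $F_\gamma$ be the result of applying $F_{x_{i-1}x_ix_{i+1}}$ for $i=1,\ldots,k-1$ in turn. It is the identity when $k=1$.

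An edge $x\to y$ is \defn{carrying} for $u$ if $u(x\to y)>u(y\to x)$. A path is carrying if all its edges are.

\begin{lemma}[Extracting paths]\label{lem:carry}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The odometer of a walk from $x$ to $y\neq x$ has a carrying path from $x$ to $y$.
\item If $u$ is balanced and $y\to z$ is carrying, then there is a carrying path from $z$ to $y$.
\item If $\gamma=(x_0,\ldots,x_k)$ is carrying for $u$, then
\[
0\leq u(x_k\to x_{k-1})<u(x_{k-1}\to x_k)\leq F_\gamma\bigl(u(x_0\to x_1)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $S$ be the finite set of vertices reachable from $x$ along carrying edges. The net flow across each edge leaving $S$ is at most zero. If $y\notin S$, the total net flow out of $S$ is one, a contradiction.

For (b), let $S$ be the set reachable from $z$. If $y\notin S$, then the total net flow out of $S$ is negative, whereas balance makes it zero.

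For (c), put $a_i\coloneqq u(x_i\to x_{i+1})$. Since $u(x_i\to x_{i-1})<a_{i-1}$, \eqref{eq:transfer} gives $a_i\leq F_{x_{i-1}x_ix_{i+1}}(a_{i-1})$. Iterate, using monotonicity.
\end{proof}

\section{From a path estimate to shape and range}\label{sec:reduction}

This section reduces Theorem~\ref{thm:main} to one estimate on the maps $F_\gamma$. Sections~\ref{sec:unit} and~\ref{sec:weighted} verify it in the two cases.

\begin{proposition}\label{prop:reduction}
Let $G$ be a weighted periodic graph. Suppose that there are $\delta,\theta,C>0$ such that, for every vertex $x$, integer $a\geq1$, and real $r\geq0$,
\begin{equation}\label{eq:path}
\P\bigl\{\text{some path $\gamma$ from $x$ has }F_\gamma(a)>(a-\delta|\gamma|+r)^+\bigr\}\leq Ce^{-\theta r}.
\end{equation}
Then conclusions \textup{(i)--(iii)} of Theorem~\ref{thm:main} hold.
\end{proposition}

We assume \eqref{eq:path} throughout the section. The integer $N$ is large, and $r\coloneqq\lceil\log^2N\rceil$.

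\subsection{Recurrence and rough bounds}

Call $\omega$ \defn{regular} at scale $N$ if
\[
F_\gamma(a)\leq(a-\delta|\gamma|+r)^+
\]
for all $a\leq N^4$ and all paths $\gamma$ that start within graph distance $N^4$ of $o$. By \eqref{eq:path}, regularity is overwhelming.

\begin{lemma}\label{lem:rough}
Let $\omega$ be regular, let $d_G(o,x)\leq N^3$, and let $0\leq n\leq N^3$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $u$ be an odometer and $d_G(o,y)<N^4$. If $u(e)<N^4$ for some edge $e$ leaving $y$, then the values of $u$ on the edges leaving $y$ differ by at most $r+1$.
\item The walk from $x$ completes $n$ circuits, and for all $y$,
\[
U^{x,n}(y)\leq\bigl(n-\delta d_G(x,y)+4r\bigr)^+.
\]
During these circuits each directed edge is used fewer than $n+6r$ times.
\item $|U^{x,n}(y)-U^{x,n}(z)|\leq4r$ whenever $y\sim z$.
\end{enumerate}
In particular,
\begin{equation}\label{eq:rough}
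\min\{n,\delta d_G(x,y)-4r\}\leq\tau_n(x,y)\leq4r\,d_G(x,y)+1.
\end{equation}
\end{lemma}

\begin{proof}
For (a), let $k$ be the least of these values. Apply \eqref{eq:transfer} with $a=k+1$, and then regularity for paths of length two.

For (b), stop the walk at a vertex $y\ne x$ before it completes $n$ circuits, and let $u$ be its odometer. By (a), each edge leaving $x$ has been used at most $n+r+1$ times. Lemma~\ref{lem:carry}(a),(c) give a path $\gamma$ from $x$ to $y$ and an edge $e$ leaving $y$ with
\[
0\leq u(e)\leq n+2r-\delta|\gamma|.
\]
Hence $d_G(x,y)\leq(n+2r)/\delta$. By (a), even after the next departure from $y$, the normalized odometer at $y$ is at most $n+3r+2-\delta d_G(x,y)$. Only finitely many steps are compatible with these bounds, so the circuits are completed. The bound on edges follows from (a).

For (c), write $u=u^{x,n}$ and $U=U^{x,n}$. It suffices to bound $U(y)-U(z)$ when $U(y)>0$. If $u(y\to z)\leq u(z\to y)$, then (a) gives $U(y)\leq U(z)+2r+2$. Otherwise, Lemma~\ref{lem:carry}(b) gives a carrying path from $z$ to $y$. Its first edge is used at most $U(z)+r+1$ times. By Lemma~\ref{lem:carry}(c) and regularity, some edge leaving $y$ is used at most $U(z)+2r$ times. Thus $U(y)\leq U(z)+3r+1$.
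\end{proof}

\begin{proof}[Proof of conclusion \textup{(i)}]
By the Borel--Cantelli lemma, $\omega$ is almost surely regular at all large scales. Hence the walks from all vertices complete all their circuits. Each stack contains every outgoing edge infinitely often, so the set of vertices visited infinitely often is closed under taking neighbors.
\end{proof}

In particular, all the passage times are almost surely defined.

\subsection{Early and late rings}

We now show that a passage time depends on only a window of the clocks. Let $\sigma^j\omega\coloneqq(\omega_{e,i+j})_{e,\,i\geq0}$. This array has the law of $\omega$.

\begin{lemma}\label{lem:window}
Let $0\leq j\leq n\leq N^2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On an overwhelming event, $\tau_n(o,\cdot)$ agrees with a function of $(\omega_{e,i})_{e,\,i<n+6r}$.
\item Put $D\coloneqq n-j-7r$. On an overwhelming event, for all $y$,
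\[
\tau_n(o,y;\omega)\wedge D=\tau_{n-j}(o,y;\sigma^j\omega)\wedge D.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Until some directed edge has been used $n+6r$ times, the walk consults only the variables listed in (a). Thus (a) follows from Lemma~\ref{lem:rough}(b).

For (b), we mark with a prime everything computed from $\sigma^j\omega$. Let $W$ be the ball of graph radius $N^3$ about $o$.

\emph{Step~1.} We show that, on an overwhelming event, $\omega$ and $\sigma^j\omega$ are regular and
\begin{equation}\label{eq:match}
K_e\bigl(i+j\deg(y)\bigr)=K'_e(i)+j
\end{equation}
whenever $e$ leaves $y\in W$ and $3r\leq i/\deg(y)\leq2N^2$.

We have $e^{-\beta j}\zeta_e(k+j)=\zeta'_e(k)+e^{-\beta j}\zeta_e(j)$. The last term is independent of $\sigma^j\omega$ and has mean at most $C$. For distinct edges $e,f$ and $k,l\geq r$, the difference $\zeta'_e(k)-\zeta'_f(l)$ has a density bounded by $Ce^{-\beta r}$. Therefore
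\begin{equation}\label{eq:order}
\zeta'_e(k)<\zeta'_f(l)\quad\Longleftrightarrow\quad\zeta_e(k+j)<\zeta_f(l+j)
\end{equation}
fails with probability at most $Ce^{-\beta r}$. On an overwhelming event both arrays are regular, and \eqref{eq:order} holds for all distinct edges with a common tail in $W$ and all $k,l\in[r,N^3]$.

Fix $y$ and $i$ as above. By Lemma~\ref{lem:rough}(a), the counts $k_e\coloneqq K'_e(i)$ lie in $[r,N^3-1]$. They satisfy $\zeta'_e(k_e)<\zeta'_f(k_f+1)$ for distinct $e,f$ leaving $y$. By \eqref{eq:order}, $\zeta_e(k_e+j)<\zeta_f(k_f+j+1)$. Hence the numbers $k_e+j$ are the counts of an initial segment of the stack of $\omega$ at $y$. This proves \eqref{eq:match}.

\emph{Step~2.} We compare $u\coloneqq u^{o,n}$ and $u'\coloneqq(u^{o,n-j})'$. By Lemma~\ref{lem:rough}(b), $W$ contains both supports and their neighbors.

Let $\phi'\coloneqq\max_{z\in W}(u^{z,3r})'$. It is balanced for $\sigma^j\omega$, it is at least $3r\deg$ on $W$, and it is at most $7r\deg$ everywhere. Define
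\[
v\coloneqq\max\{u-j\deg,\ \phi'\}.
\]
We claim that $I'v\geq v$. Where $v(y)=\phi'(y)$, this follows from monotonicity. At any other $y$ we have $u(y)>0$, so each neighbor $z$ lies in $W$ and satisfies $3r\leq v(z)/\deg(z)\leq2N^2$. By \eqref{eq:match},
\[
K_{z\to y}(u(z))\leq K_{z\to y}\bigl(v(z)+j\deg(z)\bigr)=K'_{z\to y}(v(z))+j.
\]
Summing over $z\sim y$ gives $u(y)\leq I'v(y)+j\deg(y)$, as claimed. By Lemma~\ref{lem:action}, $v$ is balanced for $\sigma^j\omega$ and $u'\leq v$.

For the reverse inequality, let $\phi\coloneqq\max_{z\in W}u^{z,j+3r}$. Put $v\coloneqq\max\{u'+j\deg,\phi\}$ on $W$ and $v\coloneqq\phi$ elsewhere. Wherever $v(y)>\phi(y)$ we have $u'(y)>0$, and \eqref{eq:match} gives $K'_{z\to y}(u'(z))+j\leq K_{z\to y}(v(z))$ for each $z\sim y$. So $Iv\geq v$ everywhere, and $u\leq v$. Since $\phi\leq(j+7r)\deg$, the two inequalities together give
\[
\max\{u/\deg-j,\ 7r\}=\max\{u'/\deg,\ 7r\}.
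\]
Taking integer parts proves (b).
\end{proof}

\subsection{Subadditivity in distribution}

For $y\in\Lambda$, define
\[
n_y\coloneqq\lceil|y|^{3/2}\rceil,
\qquad
\xi_y\coloneqq\tau_{n_y}(o,y)^+.
\]
Call $y\in\Lambda$ \defn{admissible} if $N^{1/10}\leq|y|\leq N$. For such $y$ we always have $\xi_y\leq N^2$. When $\omega$ is regular, \eqref{eq:rough} gives
\begin{equation}\label{eq:xi}
\xi_y\leq Cr|y|<n_y-7r.
\end{equation}

\begin{lemma}\label{lem:restart}
Let $0\leq n\leq N^2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $y$ is admissible, the laws of $\tau_n(o,y)^+\wedge(n-7r)$ and $\xi_y\wedge(n-7r)$ are at negligible total variation distance.
\item Let $y_1,\ldots,y_k$ be admissible, with $k\leq N$. Let $\xi^{(1)},\ldots,\xi^{(k)}$ be independent, with $\xi^{(i)}$ distributed as $\xi_{y_i}$. Then, up to a negligible additive error, for every $s\in\R$,
\[
\P\{\tau_n(o,y_1+\cdots+y_k)\geq s\}\leq\P\Bigl\{\sum_{i=1}^k(\xi^{(i)}+14r)\geq s\Bigr\}.
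\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{lem:window}(b) to the larger of $n$ and $n_y$, with $j=|n-n_y|$. If $n\leq n_y$, this is the claim. If $n>n_y$, the truncation at $n_y-7r$ has no effect, by \eqref{eq:xi}.

We prove (b) by induction on $k$, simultaneously for all $n$. Each step adds a negligible error that does not depend on $k$, and the case $k=0$ is trivial. Put
\[
y\coloneqq y_1+\cdots+y_k,
\qquad
Z\coloneqq\tau_n(o,y_1)^+\wedge(n-7r).
\]
If $Z>n-14r$, then $\tau_n(o,y)\leq n\leq Z+14r$.

Otherwise $Z=h$ for an integer $h\in[0,n-14r]$. Put $m\coloneqq n-h-14r$. On $\{Z=h\}$, \eqref{eq:triangle} gives
\[
\tau_n(o,y)\leq h+14r+\tau_m(y_1,y).
\]
The event $\{Z=h\}$ is determined by $\tau_n(o,y_1)\wedge(h+1)$. By Lemma~\ref{lem:window}(b), up to negligible probability it depends only on the variables $\omega_{e,i}$ with $i\geq n-h-1-7r$. By Lemma~\ref{lem:window}(a) and translation invariance, up to negligible probability $\tau_m(y_1,y)$ depends only on those with $i<n-h-8r$. These two families are independent.

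Apply the induction hypothesis to $\tau_m(y_1,y)$ and sum over the at most $N^2$ values of $h$. Up to a negligible error,
\[
\P\{\tau_n(o,y)\geq s\}\leq\P\Bigl\{Z+14r+\sum_{i=2}^k(\xi^{(i)}+14r)\geq s\Bigr\},
\]
with independent summands. Part (a) lets us replace $Z$ by $\xi^{(1)}$.
\end{proof}

\subsection{Shape and range}

We use the following theorem of \citet[Theorem~23]{dBE}. Let $\psi$ be positive and increasing with $\int_1^\infty\psi(s)s^{-2}\,ds<\infty$. If $a_{k+l}\leq a_k+a_l+\psi(k+l)$ whenever $k\leq l\leq2k$, then $a_k/k$ converges to a limit in $[-\infty,\infty)$.

\begin{proposition}\label{prop:limit}
There is a convex, positively homogeneous function $\mu$ on $\R^d$ with $c|x|\leq\mu(x)\leq C|x|$ and the following properties. For every $z\in\Lambda$, we have $\E\xi_{kz}/k\to\mu(z)$. Almost surely, for all $z\in\Lambda$ and all integers $m\geq1$,
\begin{equation}\label{eq:dyadic}
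\lim_{j\to\infty}2^{-j}\,U^{o,m2^j}(2^jz)=(m-\mu(z))^+.
\end{equation}
\end{proposition}

\begin{proof}
Set $\mu(0)\coloneqq0$ and fix $z\neq0$. In the next three paragraphs, constants in the error terms may depend on $z$.

Put $a_k\coloneqq\E\xi_{kz}$. For $k\leq l\leq2k$, Lemma~\ref{lem:restart}(b) with $N=\lceil(k+l)|z|\rceil$ gives
\[
a_{k+l}\leq a_k+a_l+C\log^2(k+l).
\]
The negligible error is harmless because $\xi_{(k+l)z}\leq N^2$. Hence $\alpha_k\coloneqq a_k/k$ converges to some $\mu(z)\in[0,\infty)$.

Clearly $\mu(kz)=k\mu(z)$ for integers $k\geq1$. The same lemma, applied to $kz$ and $kz'$, gives $\mu(z+z')\leq\mu(z)+\mu(z')$. Thus $\mu$ extends to a convex, positively homogeneous Lipschitz function on $\R^d$. By \eqref{eq:rough}, $\mu(z)\geq\delta\liminf_k d_G(o,kz)/k$, which gives the lower bound.

Let $b_k\coloneqq\Var(\xi_{kz})/k^2$. Taking second moments in Lemma~\ref{lem:restart}(b) gives
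\[
\E\xi_{2kz}^2\leq2\E\xi_{kz}^2+2a_k^2+Ck\log^2k.
\]
After division by $4k^2$, this reads
\[
b_{2k}\leq\tfrac12b_k+\alpha_k^2-\alpha_{2k}^2+Ck^{-1}\log^2k.
\]
Sum over $k=2^j$. The terms $\alpha_k^2$ telescope, so $\sum_jb_{2^j}<\infty$. By Chebyshev's inequality,
\[
\sum_j\P\bigl\{|2^{-j}\xi_{2^jz}-\mu(z)|>\varepsilon\bigr\}<\infty\qquad(\varepsilon>0).
\]

Now apply Lemma~\ref{lem:restart}(a) with $n=m2^j$, $y=2^jz$, and $N=\lceil|y|\rceil$. When $\omega$ is regular, the truncated passage time in that lemma is within $7r$ of $\tau_n(o,y)$. The Borel--Cantelli lemma gives $2^{-j}\tau_n(o,y)\to\mu(z)\wedge m$, which is \eqref{eq:dyadic}.
\end{proof}

To interpolate between the points in \eqref{eq:dyadic}, we remove the factor $r$ from Lemma~\ref{lem:rough}(c) at large distances.

\begin{lemma}\label{lem:lipschitz}
Almost surely, for every fixed $A$ and uniformly over vertices with $|x|,|x'|\leq An$,
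\[
|U^{o,n}(x)-U^{o,n}(x')|\leq C|x-x'|+o(n).
\]
\end{lemma}

\begin{proof}
Let $z_1,\ldots,z_d$ be a basis of $\Lambda$, and put $b\coloneqq\lceil\sqrt N\rceil$. Let $x,x'\in\Lambda$ have norm at most $N$, and let $0\leq m\leq N$. From $x$ we can reach a point within distance $Cb$ of $x'$ in $k\leq C|x-x'|/b$ steps of the form $\pm bz_i$.

Each $\xi_{\pm bz_i}$ has mean at most $Cb$ by Proposition~\ref{prop:limit}. It is at most $Crb$ on an overwhelming event by \eqref{eq:xi}. After truncation at $Crb$, Hoeffding's inequality shows that a sum of $k$ independent such variables exceeds $Ckb+N^{0.8}$ with probability at most $\exp(-cN^{0.1}/r^2)$. Lemma~\ref{lem:restart}(b), with Lemma~\ref{lem:rough}(c) for the remaining distance, now shows that
\[
\tau_m(x,x')\leq C|x-x'|+N^{0.9}
\]
on an overwhelming event. By a union bound and the Borel--Cantelli lemma, almost surely this holds for all such $x,x',m$ once $N$ is large.

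Take $N=\lceil(A+2)n\rceil$, and apply \eqref{eq:triangle} with $m=\lfloor U^{o,n}(x)\rfloor$. This gives the claim for points of $\Lambda$. Every vertex is within bounded distance of $\Lambda$, so Lemma~\ref{lem:rough}(c) extends it to $V$.
\end{proof}

\begin{proof}[Proof of conclusions \textup{(ii)} and \textup{(iii)}]
\emph{Step~1.} We show that, almost surely,
\begin{equation}\label{eq:cone}
\sup_{x\in V}\bigl|U^{o,n}(x)-(n-\mu(x))^+\bigr|=o(n).
\end{equation}
Both terms vanish when $|x|>Cn$. Fix a large integer $M$. For large $n$, choose $j$ with $M\leq n2^{-j}<2M$, and put $m\coloneqq\lfloor n2^{-j}\rfloor$. Then
\[
U^{o,m2^j}\leq U^{o,n}\leq U^{o,(m+1)2^j}.
\]
Every vertex with $|x|\leq Cn$ is within $C2^j$ of a point $2^jz$ with $z\in\Lambda$ and $|z|\leq CM$. Only finitely many pairs $(m,z)$ occur. By \eqref{eq:dyadic} and Lemma~\ref{lem:lipschitz}, the supremum in \eqref{eq:cone} is at most $Cn/M+o(n)$. Let $M\to\infty$.

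\emph{Step~2.} Let $T(n)$ be the time at which the walk from $o$ completes $n$ circuits. We show that, for every $\varepsilon\in(0,1)$ and all large $n$,
\begin{equation}\label{eq:sandwich}
V\cap(1-\varepsilon)nB\subseteq R_{T(n)}\subseteq(1+\varepsilon)nB.
\end{equation}
The first inclusion follows from \eqref{eq:cone}. For the second, suppose that the walk is at $y\notin nB$ before time $T(n)$. Take a carrying path from $o$ to $y$, and let $x$ be its first vertex outside $nB$. By \eqref{eq:cone}, each edge leaving $x$ has been used $o(n)$ times. Lemma~\ref{lem:carry}(c) and regularity at scale $n$ show that the part of the path after $x$ has length $o(n)$. Hence $\mu(y)\leq n+o(n)$.

\emph{Step~3.} Let $\varrho$ be the number of directed edges per unit volume. Summing \eqref{eq:cone} over the $O(n^d)$ relevant vertices gives
\[
T(n)=\sum_xu^{o,n}(x)\sim\varrho\,n^{d+1}\int_{\R^d}(1-\mu)^+=\frac{\varrho\vol(B)}{d+1}\,n^{d+1}.
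\]
If $T(n)\leq t<T(n+1)$, then $n\sim\kappa t^{1/(d+1)}$, where
\[
\kappa\coloneqq\left(\frac{d+1}{\varrho\vol(B)}\right)^{1/(d+1)}.
\]
Since $L_t$ and $R_t$ increase with $t$, \eqref{eq:cone} gives (ii) and \eqref{eq:sandwich} gives (iii). This completes the proof of Proposition~\ref{prop:reduction}.
\end{proof}

\section{Equal weights}\label{sec:unit}

We verify \eqref{eq:path} by a first-moment bound. For distinct neighbors $x,z$ of $y$, define
\[
M_{xyz}\coloneqq\sup_{a\geq1}\E\exp\Bigl(\frac\beta2\bigl(F_{xyz}(a)-a\bigr)\Bigr).
\]
For a path $\gamma$, let $M_\gamma$ be the product of these numbers over its consecutive triples. The next two lemmas allow arbitrary weights.

\begin{lemma}\label{lem:first-moment}
Suppose that there are $\eta<1$ and $C$ such that, for all $x$ and $k$, the sum of $M_\gamma$ over paths of length $k$ from $x$ is at most $C\eta^k$. Then \eqref{eq:path} holds.
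\end{lemma}

\begin{proof}
Let $\theta\coloneqq\beta/2$. The maps composing $F_\gamma$ use the stacks at distinct vertices, so they are independent. They all fix zero. Conditioning on them in turn gives
\[
\E\bigl[e^{\theta(F_\gamma(a)-a)};\,F_\gamma(a)\geq1\bigr]\leq M_\gamma.
\]
By Markov's inequality and a union bound, the probability in \eqref{eq:path} is at most
\[
Ce^{-\theta r}\sum_{k\geq1}(\eta e^{\theta\delta})^k.
\]
Choose $\delta>0$ with $\eta e^{\theta\delta}<1$.
\end{proof}

\begin{lemma}\label{lem:one-vertex}
Put $q\coloneqq e^{-\beta/2}$, $w^-\coloneqq w_{yx}$, and $w^+\coloneqq w_{yz}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $w^+=w^-$, then $M_{xyz}\leq1-\frac12(1-q)^2$.
\item If $\beta\geq1$, then $M_{xyz}\leq\dfrac{w^+}{w^++w^-}+Cq$, where $C$ depends only on $w^+/w^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $a\geq1$, and put
\[
Y\coloneqq e^{\beta(F_{xyz}(a)-a)},
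\qquad
p\coloneqq\P\{Y\geq1\}=\P\{\zeta_{y\to z}(a)<\zeta_{y\to x}(a)\}.
\]
Let $J(t)$ be the number of rings of $y\to z$ by clock time $t$. This is a birth process with rate $w^+e^{-\beta J}$, dominated by a Poisson process. Thus $e^{\beta J}$ has constant drift, and
\[
\E e^{\beta J(t)}=1+w^+(e^\beta-1)t.
\]
We have $F_{xyz}(a)=J(\zeta_{y\to x}(a))$. The time $\zeta_{y\to x}(a)$ is independent of $J$ and has mean $(e^{\beta a}-1)/(w^-(e^\beta-1))$. Hence
\begin{equation}\label{eq:mean}
\E Y=e^{-\beta a}+\frac{w^+}{w^-}(1-e^{-\beta a}).
\end{equation}

The variable $Y$ is an integer power of $q^2$. Let $s\coloneqq q/(1+q)$, and consider the concave function $g(v)\coloneqq\sqrt v-sv$. It increases on $[0,1]$, and $g(1)=g(q^{-2})=1-s$. Therefore $g(Y)\leq1-s$ when $Y\geq1$, and $g(Y)\leq q-sq^2$ otherwise. Taking expectations,
\begin{equation}\label{eq:root}
\E\sqrt Y\leq s\,\E Y+p(1-s)+(1-p)(q-sq^2).
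\end{equation}

If $w^+=w^-$, then $\E Y=1$ by \eqref{eq:mean}, and $p=1/2$ by symmetry. The right side of \eqref{eq:root} is then $(1+2q-q^2)/2$, which proves (a).

For (b), \eqref{eq:mean} and \eqref{eq:root} give $\E\sqrt Y\leq p+Cq$. Keeping only the last summand of $\zeta_{y\to z}(a)$ shows that
\[
p\leq\P\left\{\frac{\omega_{y\to z,a-1}}{w^+}<\frac{\omega_{y\to x,a-1}}{w^-}+e^{-\beta(a-1)}\zeta_{y\to x}(a-1)\right\}.
\]
The three variables here are independent. The first has density at most $w^+$, and the third has mean at most $q^2/(w^-(1-q^2))$. Hence $p\leq w^+/(w^++w^-)+Cq^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textup{(a)}]
Choose $\lambda'>\lambda(G)$ such that $\eta\coloneqq\lambda'(1-\frac12(1-q)^2)<1$. There are at most $C(\lambda')^k$ paths of length $k$ from any vertex. By Lemma~\ref{lem:one-vertex}(a), the hypothesis of Lemma~\ref{lem:first-moment} holds. Apply Proposition~\ref{prop:reduction}.
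\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
The second factor in \eqref{eq:criterion} decreases strictly from $1$ to $1/2$ as $\beta$ increases from $0$ to $\infty$.

For (i), this factor is less than $0.54$ at $\beta=6.4$. The connective constant of the honeycomb lattice is $\sqrt{2+\sqrt2}<1.85$ \citep{DCS}, and $0.54\cdot1.85<1$.

For (ii), it suffices to show that $\lambda(G)<2$. We argue as in \citet[Proposition~4.2]{BP}. Choose $j$ such that every ball of radius $j$ has fewer than $2^j$ vertices. A directed edge has at most $4^j$ nonbacktracking continuations by $2j$ steps. Suppose that there are exactly $4^j$ and that all are self-avoiding. Then two distinct continuations by $j$ steps have the same endpoint. Follow one until it first rejoins the other, and return along the other. This is a nonbacktracking continuation by at most $2j$ steps that repeats a vertex, a contradiction. Hence $\lambda(G)^{2j}\leq4^j-1$.

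For (iii), let $\Delta$ be the maximum degree. Replacing every edge by a path of $k$ edges gives a graph with connective constant at most $\Delta^{1/k}$, which tends to one.
\end{proof}

\section{Anisotropic weights on $\Z^d$}\label{sec:weighted}

For $d\geq2$ the connective constant of $\Z^d$ exceeds two, so \eqref{eq:criterion} fails. Unequal weights help by penalizing paths that turn often.

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textup{(b)}]
In this proof constants depend only on the weights. For $\beta\geq1$, Lemma~\ref{lem:one-vertex}(b) gives
\[
M_{xyz}\leq(1+Ce^{-\beta/2})\,\sqrt{\frac{w^+}{w^-}}\cdot\frac{\sqrt{w^+w^-}}{w^++w^-}.
\]
Along a path the factors $\sqrt{w^+/w^-}$ telescope, and their product is bounded. A path arriving parallel to the $i$th axis has at most one straight continuation and at most two along each other axis. The sum of the last factor over these continuations is at most
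\[
\eta_0\coloneqq\max_i\Bigl(\frac12+2\sum_{j\neq i}\frac{\sqrt{w_iw_j}}{w_i+w_j}\Bigr),
\]
and $\eta_0<1$ by \eqref{eq:anisotropy}. Thus the sum of $M_\gamma$ over paths of length $k$ from a vertex is at most $C\eta^k$, where $\eta\coloneqq(1+Ce^{-\beta/2})\eta_0$. For large $\beta$ we have $\eta<1$. Apply Lemma~\ref{lem:first-moment} and Proposition~\ref{prop:reduction}.
\end{proof}

\section{Open questions}\label{sec:open}

Proposition~\ref{prop:reduction} applies to any weighted periodic graph and any $\beta>0$. The restrictions in Theorem~\ref{thm:main} come from the verification of \eqref{eq:path}, which we do not claim is necessary for the conclusions.

\begin{problem}[The square lattice]
Do the conclusions of Theorem~\ref{thm:main} hold on $\Z^2$ with equal weights and large $\beta$? In the limit $\beta\to\infty$, the first circuit is that of an Eulerian walker with independent uniform cyclic orders and initial rotors. A given path is then live at each internal vertex with probability $1/2$, so counting paths cannot succeed.
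\end{problem}

\begin{problem}[Weak repulsion]
Is the walk on the honeycomb lattice recurrent for every $\beta>0$? On a fixed periodic graph with $d\geq3$, is it transient for small $\beta$? Together with Theorem~\ref{thm:main}, the latter would give a phase transition.
\end{problem}

\begin{problem}[The position of the walker]
Does $t^{-1/(d+1)}X_t$ converge in law to the uniform distribution on $\kappa B$? Conclusion (ii) is consistent with this, and on $\Z$ it is the theorem of \citet{MPV}.
\end{problem}

\end{document}
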